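\documentclass[reqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\fP}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\e}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\lc}{\lambda_{\mathrm c}}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Noise-induced synchronization as a phase transition:\\
Stochastic resonance in the two-dimensional Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove that the nearest-neighbour Ising model on $\Z^2$, evolving at low temperature in a weak and slow periodic field, undergoes a dynamic phase transition. For a generic waveform, we determine when the system is ergodic. Above an explicit noise threshold there is a single periodic state, and above a second one this state is synchronized with the signal. Below the first threshold, two periodic states of opposite magnetization coexist if and only if the median and the midrange of the signal have opposite signs. Coexistence therefore holds on a whole interval of values of a static bias, whereas in equilibrium any bias destroys it. The reason is that the forcing pushes diagonal interfaces and interfaces parallel to the axes in opposite directions, so that large droplets of either sign shrink.
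\end{abstract}

\leftline{\small 2020 {\it Mathematics Subject Classification.\/} 60K35, 82C26 (primary), 82C20, 82C24 (secondary).}

\section{Introduction}

A bistable system can follow a weak periodic signal only with the help of noise. For a particle in a double-well potential, Freidlin \cite{Fr} proved that the motion becomes nearly periodic when the period exceeds the relevant Kramers time. Berglund and Gentz \cite{BG} described the effect path by path, for moderately long periods. They found a threshold noise intensity below which the particle is likely to remain in its well during a period, and above which it is likely to change wells at a definite phase of the signal. Finer results on the transition times were obtained in \cite{BG14,B21}.

For one particle, this threshold marks a crossover. However weak the noise, the process has a unique periodic law and eventually forgets where it started. A phase transition requires infinitely many coupled elements. If each double well is replaced by a two-state element, as in \cite{McW}, and neighbours are coupled ferromagnetically, one obtains the kinetic Ising model in an oscillating field. Mean-field theory \cite{TdO} and many simulations \cite{LP,SRN,CA} indicate that this model has a \emph{dynamic phase transition}. On one side the magnetization keeps its sign forever, and on the other it locks onto the signal.

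We know of no earlier proof of this transition on a finite-dimensional lattice. The forcing destroys reversibility, so there is no Gibbs measure to which Peierls' argument could be applied. The theory of metastability \cite{NS,DS,CM} gives the lifetime of a phase in a constant adverse field, and thus tells whether the phase survives one period. But droplets of every size appear in an infinite system, and the question is whether the very large ones grow or shrink over many periods.

We answer this question for the Metropolis dynamics on $\{-1,+1\}^{\Z^2}$, in which the spin $\xi(x)$ flips at rate
\begin{equation}\label{rates}
\exp\Bigl\{-\beta\Bigl[\xi(x)\Bigl(\sum_{y\sim x}\xi(y)+F(t)\Bigr)\Bigr]_+\Bigr\},
\qquad F(t)=\lambda(t/T).
\end{equation}
The signal $\lambda$ is continuous and $1$-periodic, with maximum $\lambda_+>0$ and minimum $-\lambda_-<0$. Its \emph{midrange} is $(\lambda_+-\lambda_-)/2$. Its \emph{median} $\med\lambda$ is that of its value at a uniformly distributed phase. As in \cite{Fr}, the period is exponentially long, $T\approx\e^{\beta\mu}$, and we assume $\mu\ge2$. For a given large $T$, the number $\mu$ is the noise intensity $1/\beta$ in units of $1/\log T$. Let $\e^{\beta\kappa(h)}$ be the lifetime of a phase in a constant adverse field of strength $h$; the function $\kappa$ is given in \eqref{kappa}.

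Take any waveform whose midrange and median are non-zero, and give it a sufficiently small amplitude. By symmetry, let the midrange be positive. For large $\beta$ we obtain the following picture (Theorem~\ref{thm_diag}).
\begin{itemize}
\item If $\mu<\kappa(\lambda_+)$ and the median is negative, the system is not ergodic. There are two periodic states whose magnetizations stay exponentially close to $+1$ and to $-1$.
\item If $\mu<\kappa(\lambda_+)$ and the median is positive, the system is ergodic. Only the plus state survives.
\item If $\kappa(\lambda_+)<\mu<\kappa(\lambda_-)$, the system is ergodic with magnetization close to $+1$, whatever the median.
\item If $\mu>\kappa(\lambda_-)$, the system is ergodic and synchronized. The magnetization switches between values close to $+1$ and $-1$ at explicit phases of the signal.
\end{itemize}
The mean of the signal plays no role. If a static bias is added to a waveform whose median and midrange differ, the two have opposite signs on an interval of biases. The coexistence line of the equilibrium model thus opens up into a region. By contrast, the numerical literature, which concerns higher temperatures, describes the ordered phase by a single conjugate field, as in equilibrium \cite{Robb,Yu}.

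The mechanism is the following. At low temperature, a diagonal interface advances by flipping corner spins. Its speed depends, to leading order, only on the sign of the field, so the median decides its net motion. An interface parallel to an axis must nucleate each new row. Its speed $\e^{-\beta(1-|F|/2)}$ is so sensitive to the field that the largest value of $|F|$ decides its net motion. With positive midrange and negative median, the rectangle circumscribing a minus droplet shrinks, and so does the diamond circumscribing a plus droplet.

That such erosion leads to stability is Toom's discovery \cite{Toom}, and we use the version of his contour argument due to Swart, Szab\'o and Toninelli \cite{SST}. Bennett and Grinstein \cite{BeG} explained why it produces coexistence on open sets of parameters. Orientation-dependent interface motion was identified as a cause of such coexistence in the quadratic contact process \cite{LGE}. Closest in spirit are the squeezing codes of Lake and Ro \cite{LR}, cellular automata in which the two phases expand in different directions at alternate times. These and other eroding rules can be realized by specially designed driven systems \cite{LR,SLK}. In \eqref{rates}, the interaction is the standard one, the field is uniform and arbitrarily weak, and motion along the axes is itself caused by the noise. Our main work is to control an interface of any orientation as it crosses a metastable phase which already contains growing droplets.

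One important case stays open. Signals with $\lambda(\varphi+\frac12)=-\lambda(\varphi)$, such as the pure cosine, have zero median and zero midrange. For them we prove synchronization above the threshold, but not coexistence below it. We do obtain coexistence for arbitrarily small perturbations of a weak cosine.

Section~\ref{sec_res} states the theorems, and Section~\ref{sec_basic} collects basic estimates. Sections~\ref{sec_fav} and~\ref{sec_adv} treat fields favourable and adverse to the plus phase. Section~\ref{sec_per} combines them to prove the theorems.

\section{Results}\label{sec_res}

\subsection{Preliminaries}

We construct all solutions on one probability space. Each site carries two independent Poisson processes of rate $1$ on $\R$, the \emph{plus rings} and the \emph{minus rings}. Each ring has an independent mark $U$, uniform on $[0,1]$. At a ring of sign $\pm$ at $(x,t)$, the spin at $x$ is set to $\pm1$ if
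\[
U\le\exp\Bigl\{-\beta\Bigl[\mp\Bigl(\sum_{y\sim x}\xi(y)+F(t)\Bigr)\Bigr]_+\Bigr\},
\]
and is left unchanged otherwise. This defines random maps $\Phi_{r,t}$ from the configuration at time $r$ to the one at time $t$. They are increasing in the configuration and in $F$. A \emph{trajectory} is a family satisfying $\xi_t=\Phi_{r,t}(\xi_r)$.

Write $+$ and $-$ for the constant configurations. The monotone limits $\xi^\pm_t=\lim_{r\to-\infty}\Phi_{r,t}(\pm)$ are the largest and smallest trajectories defined for all times. Their laws are $T$-periodic, and we set $m^\pm(t)=\E\,\xi^\pm_t(0)$. The system is \emph{ergodic} if $\xi^+=\xi^-$ almost surely. It then has a unique periodic law, which attracts all initial conditions, and we write $m=m^\pm$.

For $0<h\le1$ let
\begin{equation}\label{kappa}
\Gamma(h)=\max_{n\in\mathbb N}\bigl[4n-h(n^2-n+1)\bigr],
\qquad
\kappa(h)=\frac{\Gamma(h)+2-h}3 .
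\end{equation}
The maximum is attained at $n=\lceil2/h\rceil$ and is the energy of a critical droplet \cite{NS}. Completing the square gives
\begin{equation}\label{Gbounds}
\frac4h+2-h\le\Gamma(h)\le\frac4h+2-\frac{3h}4 .
\end{equation}
The function $\kappa$ is a continuous decreasing bijection from $(0,1]$ to $[2,\infty)$. We use the following theorem of Dehghanpour and Schonmann \cite{DS}; see also \cite[Theorem~1.1]{CM}.
\begin{itemize}
\item[(DS)] There is $h_0\in(0,1]$ such that, for $F\equiv h\in(0,h_0)$, $\mu'>\kappa(h)$ and any finite $Q\subset\Z^2$, the probability that $\Phi_{0,\e^{\beta\mu'}}(-)$ is plus on $Q$ tends to $1$ as $\beta\to\infty$.
\end{itemize}
Throughout the paper, $\lambda$ is fixed, $\lambda_\pm\in(0,1]$, and $T=T(\beta)$ satisfies $\beta^{-1}\log T\to\mu\in[2,\infty)$. We call $\lambda$ \emph{weak} if $\lambda_\pm<h_0$. All statements are for sufficiently large $\beta$. The letters $c,C$ denote positive constants independent of $\beta$.

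\subsection{Below the threshold}

We consider two conditions:
\begin{itemize}
\item[(D)] $\med\lambda>0$ and $\mu<\kappa(\lambda_-)$;
\item[(A)] $\lambda_+>\lambda_-$ and $3\mu<\Gamma(\lambda_-)$.
\end{itemize}
Under (D) the plus phase gains ground along the diagonals, and under (A) along the axes. Note that (A) also implies $\mu<\kappa(\lambda_-)$.

\begin{theorem}[Stability of the plus phase]\label{thm_stab}
If {\rm(D)} or {\rm(A)} holds, then $m^+(t)\ge1-\e^{-c\beta}$ for all $t\in\R$.
\end{theorem}

\begin{theorem}[Instability of the minus phase]\label{thm_uniq}
If {\rm(D)} and {\rm(A)} both hold, then the system is ergodic.
\end{theorem}

Subsections~\ref{ssec_stab} and~\ref{ssec_uniq} contain the proofs, which do not use (DS). If $\lambda$ satisfies (A) and $-\lambda$ satisfies (D), Theorem~\ref{thm_stab} shows that both phases are stable. The two conditions are open, so they also hold for $\lambda-\eps$ and $-\lambda-\eps$, respectively, for some $\eps>0$. By monotonicity, coexistence survives every perturbation of the field bounded by $\eps$, where $\eps$ does not depend on $\beta$.

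\subsection{Above the threshold}

Define the critical field $\lc$ by $\kappa(\lc)=\mu$.

\begin{theorem}[Synchronization]\label{thm_sync}
Let $\lambda$ be weak and $\lambda_+\vee\lambda_->\lc$. Then the system is ergodic, and for all $r\le t$,
\begin{equation}\label{coal}
\fP\bigl\{\Phi_{r,t}(+)(0)\ne\Phi_{r,t}(-)(0)\bigr\}\le\e^{-\beta\lfloor(t-r)/2T\rfloor}.
\end{equation}
Moreover, let $\varphi_1\le\varphi_2\le\varphi_1+1$ be such that $\lambda(\varphi_1)>\lc$ and $\lambda>-\lc$ on $[\varphi_1,\varphi_2]$. Then $m\ge1-\e^{-c\beta}$ on $[\varphi_1T,\varphi_2T]$. The same holds with $(\lambda,m)$ replaced by $(-\lambda,-m)$.
\end{theorem}

This is shown in Subsection~\ref{ssec_sync}. The lattice acts as a relay which switches when the signal exceeds $\lc$ or falls below $-\lc$.

\subsection{The phase diagram}

\begin{theorem}[Dynamic phase transition]\label{thm_diag}
Let $\lambda$ be weak, with
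\begin{equation}\label{gap}
\frac1{\lambda_-}-\frac1{\lambda_+}\ge\frac12 .
\end{equation}
\begin{enumerate}
\item[\rm(a)] If $\med\lambda<0$ and $\mu<\kappa(\lambda_+)$, the system is not ergodic, and $\pm m^\pm(t)\ge1-\e^{-c\beta}$ for all $t$.
\item[\rm(b)] If $\mu<\kappa(\lambda_-)$, and either $\med\lambda>0$ or $\mu>\kappa(\lambda_+)$, the system is ergodic, and $m(t)\ge1-\e^{-c\beta}$ for all $t$.
\item[\rm(c)] If $\mu>\kappa(\lambda_-)$, the system is ergodic, and $m$ comes within $\e^{-c\beta}$ of both $+1$ and $-1$ in each period, at the phases given by Theorem~\ref{thm_sync}.
\end{enumerate}
\end{theorem}

\begin{proof}
By \eqref{Gbounds} and \eqref{gap}, $\Gamma(\lambda_-)\ge4/\lambda_++4-\lambda_->3\kappa(\lambda_+)$. So (A) holds whenever $\mu\le\kappa(\lambda_+)$. In case (a), $-\lambda$ satisfies (D), and we apply Theorem~\ref{thm_stab} to $\lambda$ and $-\lambda$. If $\med\lambda>0$ and $\mu\le\kappa(\lambda_+)$, we apply Theorems~\ref{thm_stab} and~\ref{thm_uniq}. Theorem~\ref{thm_sync} covers all other cases.
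\end{proof}

Every signal with positive midrange satisfies \eqref{gap} once it is multiplied by a small enough constant. As an example, take
\[
\lambda(\varphi)=A\bigl(\cos2\pi\varphi+a\cos4\pi\varphi+b\bigr),\qquad 0<a\le\tfrac14,\quad|a+b|<1 .
\]
This is an increasing function of $\cos2\pi\varphi$, so its midrange is $A(b+a)$ and its median is $A(b-a)$. For $b\ne\pm a$, small $A>0$ and $\mu<\kappa(\lambda_+\vee\lambda_-)$, the phases coexist if and only if $|b|<a$. For $b=0$, fixed $A<1$ and $3\mu<\Gamma(A)$, Theorem~\ref{thm_stab} gives coexistence for every sufficiently small $a>0$.

\section{Basic estimates}\label{sec_basic}

\subsection{Conventions}

We write $|x|$ for the supremum norm, and $B(x,r)$ for the corresponding closed ball in the lattice. A \emph{direction} is a vector $u\in\R^2$ with $|u|=1$. We set
\[
v(u)=\frac{|u_1u_2|}{|u_1|+|u_2|},\qquad V=120 .
\]
An event holds \emph{with overwhelming probability} (w.o.p.) if, for every $K$, its complement has probability at most $\e^{-K\beta}$ for large $\beta$. Such bounds will be uniform in the given sites, times and directions, and we intersect $\e^{O(\beta)}$ such events without comment. The events depend only on the rings, and on them our assertions hold for all trajectories at once. We omit integer parts; each auxiliary time scale is rounded to a multiple of the shorter ones into which it is divided.

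A \emph{chain} is a sequence of rings at increasing times, each at a neighbour of the site of the previous one. In a time interval of length $t$, the expected number of chains of $n$ rings ending at $x$ is at most $(8t)^n/n!$. This is at most $\e^{-n}$ for $n\ge60t$, which gives the first of the following two facts.
\begin{itemize}
\item[(F)] In a time interval of length $t\ge\beta^2$, w.o.p.\ no chain of $Vt/2$ or more rings ends at $x$. The spin at $x$ is then unaffected by changing initial spins, or deleting rings, outside $B(x,Vt)$.
\item[(P)] A Poisson variable, or a sum of independent Bernoulli variables, with mean $a$ exceeds $k\ge a$ with probability at most $(\e a/k)^k$. In particular it is w.o.p.\ at most $\beta(1\vee a)$.
\end{itemize}
A minus ring is \emph{$h$-rare} if $U\le\e^{-\beta(2-h)}$. When $F\ge-h$, a plus spin with at least three plus neighbours can flip only at such a ring. A configuration is \emph{dilute at $x$} if it has at most $\beta$ minus spins in $B(x,\e^\beta)$.

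Until the end of Section~\ref{sec_adv}, $F$ is any field obeying the stated lower bound, $\eta_t=\Phi_{0,t}(+)$, and $\xi$ is an arbitrary trajectory. Thus $\xi\le\eta$. Let
\[
\cD_t=\{x\colon\xi_t(x)\ne\eta_t(x)\}.
\]
An \emph{ancestor} of $x\in\cD_t$ at time $t'<t$ is a site $y\in\cD_{t'}$ with $|y-x|\le V(t-t')$. Its \emph{gain} in direction $u$ is $u\cdot(y-x)$. By (F), ancestors exist w.o.p.\ if $t-t'\ge\beta^2$. A positive gain expresses that the region where $\xi=\eta$ advances. We shall bound gains by an elementary covering argument: for real numbers $a_0,\dots,a_n$, the intervals $[a_{i+1},a_i]$ swept by the decreasing steps cover $(a_n,a_0)$.

\subsection{Nucleation}

For finite $Q$, let $\eta^Q$ be defined like $\eta$, after deleting all rings outside $Q$. The next lemma is a bottleneck estimate of the kind used in \cite{NS,DS}.

\begin{lemma}\label{lem_nucl}
Let $0<h\le1$, $F\ge-h$ and $|Q|,t\le\e^{O(\beta)}$. With probability at least $1-C|Q|t\,\e^{-\beta\Gamma(h)}-\e^{-c\beta^2}$, the process $\eta^Q$ is dilute at every site throughout $[0,t]$.
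\end{lemma}

\begin{proof}
By monotonicity we may take $F\equiv-h$. The dynamics is then reversible for a measure $\pi$ which gives each nearest-neighbour minus cluster $\gamma$ the weight $\e^{-\beta E(\gamma)}$. Here $E(\gamma)$ is the perimeter of $\gamma$ minus $h|\gamma|$. Let $n_1=\lceil2/h\rceil$ and $n_0=n_1(n_1-1)$, so that $\Gamma=4n_1-h(n_0+1)$.

A cluster meeting $a$ rows and $b$ columns has perimeter at least $2(a+b)$ and size at most $ab$. Hence $E(\gamma)\ge\Gamma$ if $|\gamma|=n_0+1$, and always $E(\gamma)\ge f(|\gamma|)$, where $f(n)=4\sqrt n-hn$. By concavity, $f(n)\ge f(1)+\alpha(n-1)$ on $[1,n_0]$, with $\alpha=4/(\sqrt{n_0}+1)-h\in[0,f(1)]$. So clusters of size at most $n_0$ have energy at least $3$. Several such clusters of total size at least $n_0+1$ have total energy at least
\[
2f(1)+\alpha(n_0-1)=f(1)+f(n_0)\ge\Gamma .
\]

Let $\cR$ be the set of configurations whose clusters all have size at most $n_0$, and let $\nu=\pi(\cdot\,|\,\cR)$. Erasing clusters preserves $\cR$. Therefore given clusters $\gamma_1,\dots,\gamma_j$ are all present with $\nu$-probability at most $\e^{-\beta\sum E(\gamma_i)}$. By monotonicity we may start the process from $\nu$. Its law is then at most $\nu$ on $\cR$ at all times.

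To leave $\cR$, a flip must join one site and at most four clusters $\gamma_i$ into a cluster $\gamma$ with $|\gamma|>n_0$. There are at most $C|Q|$ such patterns. Each occurs at a mean rate of at most
\[
\exp\bigl\{-\beta\max\bigl(E(\gamma),\textstyle\sum E(\gamma_i)\bigr)\bigr\}\le\e^{-\beta\Gamma},
\]
where we distinguish the cases $|\gamma|=n_0+1$ and $|\gamma|>n_0+1$.

If a configuration in $\cR$ is not dilute at $x$, at least $\beta/n_0$ clusters meet $B(x,\e^\beta)$. This has $\nu$-probability at most $(C\e^{2\beta}\e^{-3\beta})^{\beta/n_0}$. So the set $\cR'\subset\cR$ of configurations which fail to be dilute somewhere satisfies $\nu(\cR')\le\e^{-c\beta^2}$. By reversibility, the process visits $\cR'$ during $[0,t]$ with probability at most $(1+|Q|t)\nu(\cR')$.
\end{proof}

\subsection{Interfaces on short time scales}

Fix a sign and a lattice rectangle with side lengths $z_1,z_2\ge0$. Starting from one corner, declare a site completed at its first ring of that sign after the completion of its neighbours in the rectangle on the side of that corner. The time $G(z)$ needed to complete the rectangle is a last-passage time with exponential weights of mean $1$. For each $\eps>0$ and large $w$,
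\begin{equation}\label{lpp}
\fP\bigl\{\bigl|G(z)-(\sqrt{z_1}+\sqrt{z_2})^2\bigr|>\eps w\bigr\}\le\e^{-cw}
\qquad\text{for all }|z|\le2w .
\end{equation}
For a fixed aspect ratio, this is Rost's theorem \cite{Rost} with the exponential bounds of \cite{Se,Jo}. Uniformity in $z$ follows by monotonicity from finitely many shapes, including a single row and a single column.

\begin{lemma}\label{lem_step}
Let $w=\beta^2$, $0<\eps\le\frac14$, $0\le h\le1$ and $F\ge-h$. W.o.p.\ the following holds. If $\xi_{t+w}(x)=-1$ and $B(x,Vw)\times[t,t+w]$ contains no $h$-rare ring, then $\xi_t$ has a minus spin at some $y\in B(x,Vw)$ with
\[
u\cdot(y-x)\ge-(1+\eps)v(u)w .
\]
If moreover $F\ge g>0$ and the box contains no minus ring with $U\le\e^{-\beta g}$, one can achieve $u\cdot(y-x)\ge(1-\eps)v(u)w$.
\end{lemma}

\begin{proof}
Take $x=0$ and $u=(\theta,1)$ with $0\le\theta\le1$. Suppose that no such $y$ exists, and let $a$ be the claimed lower bound. By (F) and monotonicity, we may delete all rings outside $B(0,Vw)$ and assume that $\xi_t$ is plus exactly on $\Pi=\{u\cdot y\ge a\}$. We show that $\xi_{t+w}(0)=+1$.

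In the first case we also delete the plus rings. A flip requires two minus neighbours. Hence the plus set remains closed under adding $e_1$ and $e_2$, and $y$ can flip only after $y-e_1$ and $y-e_2$ are minus. Let $z=\lfloor(1+\eps)w(1,\theta^2)/(1+\theta)^2\rfloor$. The rectangle $[-z,0]$ lies in $\Pi$, so the origin cannot flip before this rectangle is completed by minus rings. By \eqref{lpp}, this takes w.o.p.\ longer than $w$.

In the second case, a site with two plus neighbours becomes plus at its next plus ring and cannot flip back. Thus $\Pi$ stays plus, which settles the case $\theta=0$. If $\theta>0$, the origin is plus once each rectangle $[0,z]$ with $z\ge0$, $z\notin\Pi$ has been completed by plus rings, starting from $z$. For these $z$, the Cauchy--Schwarz inequality gives
\[
(\sqrt{z_1}+\sqrt{z_2})^2\le(1+1/\theta)(\theta z_1+z_2)<(1-\eps)w,
\]
and we conclude by \eqref{lpp}.
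\end{proof}

Gains in two opposite directions produce many separated ancestors. Set
\[
j_0=\lfloor\log_2\beta\rfloor+1,\qquad M=1024^{j_0}\le C\beta^{10}.
\]

\begin{lemma}\label{lem_tree}
Let $Y_0,\dots,Y_{kM}\subset\Z^2$, $x\in Y_{kM}$ and $s>0$. Assume that for $i\ge1$, each $y\in Y_i\cap B(x,V(kM-i)s)$ and both $u=\pm(1,1)$, there is $y'\in Y_{i-1}\cap B(y,Vs)$ with $u\cdot(y'-y)\ge s/4$. Then $Y_0\cap B(x,VkMs)$ contains more than $\beta$ points at mutual distances at least $ks$.
\end{lemma}

\begin{proof}
Let $n_j=1024^jk$. Iterating the hypothesis, a point of $Y_{n_{j+1}}$ leads to two points of $Y_{n_j}$ at distance at least $1023\,n_js/4$ from each other. Each of these leads only to points of $Y_0$ within distance $Vn_js$ of itself. Since $1023/4-2V>1$, the $2^{j_0}$ points obtained from $x$ by splitting at each level are separated as claimed.
\end{proof}

\section{Favourable field}\label{sec_fav}

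In this section $F\ge g$ on an interval $[0,t_*]$ containing all times considered, with $0<g\le1$ and $t_*\le2T$. Rare means $0$-rare. Fix $0<\eps\le\frac14$ and $0<\delta\le g/4$, and let $s=\beta^4$. Since $\Gamma(h)\to\infty$ as $h\to0$, Lemma~\ref{lem_nucl} and (F) show that $\eta_t$ is w.o.p.\ dilute at any given site.

\begin{lemma}\label{lem_fav}
Let $t$ be a multiple of $s$. W.o.p.\ the following hold.
\begin{enumerate}
\item[\rm(a)] If $\xi_{t+s}(x)=-1$ and $B(x,Vs)\times[t,t+s]$ contains no rare ring, then $\xi_t$ has a minus spin at some $y\in B(x,Vs)$ with $u\cdot(y-x)\ge(1-\eps)v(u)s$.
\item[\rm(b)] If $\eta_t(x)=-1$, there is a rare ring within space--time distance $\beta^{15}$ of $(x,t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (P), the box in (a) contains at most $\beta$ minus rings with $U\le\e^{-\beta g}$. Apply Lemma~\ref{lem_step}, with $h=0$ and $\eps/2$, in each of the $\beta^2$ successive intervals of length $w$. Its second bound is available in all but $\beta$ of them. This proves (a).

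Suppose that there is no rare ring as in (b). Apply (a) to $\eta$, noting that $v(1,1)=\frac12$. If $t<Ms$, we reach a minus spin at time $0$, which is absurd. Otherwise Lemma~\ref{lem_tree} shows that $\eta_{t-Ms}$ is not dilute at $x$.
\end{proof}

\begin{prop}\label{prop_fav}
Let $t'<t$ be multiples of $\beta^{18}$. W.o.p.\ the following hold if $x\in\cD_t$.
\begin{enumerate}
\item[\rm(a)] If $t-t'\le\e^{\beta(1-\delta)}$, then $x$ has an ancestor at time $t'$ with gain at least $(1-2\eps)v(u)(t-t')-\beta^{17}$.
\item[\rm(b)] If $t-t'=Mr$, with $r$ a multiple of $\beta^{18}$, then $x$ has more than $\beta$ ancestors at time $t'$ at mutual distances at least $r$.
\item[\rm(c)] Let $\tau_g=\e^{\beta(1-g/2+\delta)}$ and $n=\lfloor\beta\rfloor+1$. If $t-t'=n\tau_g$ and $u\in\{\pm e_1,\pm e_2\}$, then $x$ has an ancestor at time $t'$ with gain at least $1$.
\end{enumerate}
\end{prop}

\begin{proof}
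(a) We choose successive ancestors in time steps of length $s$. Call a step regular if there is no rare ring within distance $2\beta^{15}$ of its starting point. In that case Lemma~\ref{lem_fav}(a) provides a minus spin of $\xi$, which lies in $\cD$ by Lemma~\ref{lem_fav}(b). In the other steps we take any ancestor. The function
\[
\psi(y,r)=u\cdot(y-x)-(1-\eps)v(u)(t-r)
\]
does not decrease in regular steps. In any other step it stays within $C\beta^{15}$ of its value at some rare ring.

Let $H=\eps v(u)(t-t')+\beta^{17}$. If $\psi$ ends below $-H$, the covering argument yields at least $H/C\beta^{15}$ rare rings with $|\psi|\le2H$ within distance $C\e^{\beta(1-\delta)}$ of $(x,t)$. The mean number of these rings is at most $CH\e^{-2\beta\delta}$, so (P) excludes this.

(b) By (a), Lemma~\ref{lem_tree} applies to $\cD$ with time step $\beta^{18}$.

(c) Let $u=e_2$ and $H=\beta^{19}$. We proceed in three steps.

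1. Since $\tau_g\le\e^{\beta(1-\delta)}$, (P) shows that the strip $\{y\in B(x,Vn\tau_g)\colon|y_2-x_2|\le4H\}$ has at most $\beta$ rare rings during $[t',t]$. So one of the $n$ intervals of length $\tau_g$ is free of them. By (a), we can go back through any of the intervals with gain at least $-\beta^{17}$. Do so until the end of the free interval, reaching a site $y$. Since $H-n\beta^{17}\ge1$, we are done if $y_2-x_2\ge H$. Otherwise $|y_2-x_2|<H$, and it suffices to gain $H$ in the free interval.

2. Put the origin at $y$, and suppose that this gain is impossible. At the start of the interval, $\xi$ then equals $\eta$ on $B(0,V\tau_g)\cap\{z_2\ge H\}$. By diluteness, $\xi$ is plus on two rows $k,k+1$ of this ball, with $H\le k\le2H$. Without rare rings, this double row can be attacked only by chains starting from its ends. Let $\ell=\e^{\beta(1-g/2)}$ and $I_j=[-(j+1)\ell,(j+1)\ell]\cap\Z$. By (F), $I_k\times\{k\}$ stays plus throughout the interval.

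Let $t_j$ be the time $(k-j)\tau_g/2H$ after the start of the interval. We show by downward induction that $I_j\times\{j\}$ is plus from $t_j$ to the end of the interval. For $j=0$ this contradicts $y\in\cD$.

3. Assume the claim for $j\ge1$. Using the rings of row $j-1$, define a Markov chain of intervals $J\subset I_j$, starting from $\emptyset$ at time $t_j$:
\begin{itemize}
\item the empty interval becomes a singleton at a plus ring with $U\le\e^{-\beta(2-g)}$;
\item a non-empty interval acquires an adjacent site at any plus ring there;
\item a singleton disappears at any minus ring at its site;
\item a longer interval loses an endpoint at a minus ring there with $U\le\e^{-\beta g}$.
\end{itemize}
In the absence of rare rings, $\xi$ is plus on $J\times\{j-1\}$. The chain leaves $\emptyset$ at rate at least $1/\ell$, and a singleton grows with probability at least $\frac12$. The endpoints then perform random walks with outward rate $1$ and inward rate $\e^{-\beta g}$. Hence, from any state, $J$ reaches $I_j$ within time $4|I_j|$ with probability at least $c$. Since $t_{j-1}-t_j\ge4\beta^2|I_j|$, it does so w.o.p.\ before $t_{j-1}$. The probability that an endpoint afterwards retreats by $\ell$ within time $\tau_g$ is at most $C\tau_g\e^{-\beta g\ell/2}$. This proves the claim for $j-1$.
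\end{proof}

\section{Adverse field}\label{sec_adv}

In this section $F\ge-h$ on an interval $[0,t_*]$ containing all times considered, with $0<h\le1$, $t_*\le2T$ and $\mu<\kappa(h)$. Rare means $h$-rare. Fix $0<\eps\le\frac14$ and $0<\delta<\frac14\wedge\frac12(\kappa(h)-\mu)$. Set
\begin{equation}\label{scales}
D=5\beta,\qquad\tau=\e^{\beta(1-h/2-\delta)},\qquad L=\frac{\beta^2T}\tau,\qquad
\rho=\begin{cases}T&\text{if }3\mu<\Gamma(h),\\ L\e^{\beta\delta}&\text{otherwise.}\end{cases}
\end{equation}
Since $2\le\mu<\kappa(h)$, we have
\begin{equation}\label{scales2}
\tau\ll\e^\beta\ll L,\qquad L\e^{\beta\delta}\le\rho\le T,\qquad\rho^2T\e^{-\beta\Gamma(h)}\le\e^{-c\beta}.
\end{equation}

\subsection{The metastable phase}

Supercritical minus droplets may appear within distance $T$ of the origin. We show that they remain small and sparse.

\begin{lemma}\label{lem_circ}
Let $e\in\{\pm e_1,\pm e_2\}$. W.o.p.\ the following holds. If $\xi_t$ has at most $\beta$ minus spins in $\{y\in B(x,V\tau)\colon e\cdot(y-x)\ge-D\}$, then $x$ is surrounded by a rectangular circuit in $B(x,D)$ on which $\xi$ is plus throughout $[t,t+\tau]$.
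\end{lemma}

\begin{proof}
Take $x=0$ and $e=e_2$. Consider the sites of the given region within distance $D$ of a coordinate axis. Call such a site spoiled if it is minus at time $t$ or has a rare ring in $[t,t+\tau]$. The mean number of these rings is at most $C\beta\e^{-2\beta\delta}$, so at most $2\beta$ sites are spoiled.

Within distance $D$ of the origin we can therefore find an unspoiled double row below it, another above it, and an unspoiled double column on either side. Cut off the columns below the lower double row. In the union of the four strips, each site has at least three neighbours, except on the boundary of $B(0,V\tau)$. A minus spin can thus enter this union only along a chain from that boundary. By (F), no such chain reaches $B(0,D)$.
\end{proof}

Partition $\Z^2$ into squares of side $L$, called \emph{tiles}.

\begin{prop}\label{prop_meta}
There is a random set of \emph{active} tiles such that w.o.p.:
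\begin{enumerate}
\item[\rm(a)] each ball of radius $\beta\rho$ meets at most $\beta$ active tiles;
\item[\rm(b)] at all times, $\eta$ is dilute at each $x\in B(0,T^2)$ farther than $\beta^2L$ from all active tiles.
\end{enumerate}
Furthermore,
\begin{equation}\label{density}
\fP\{\eta_t(0)=-1\}\le\e^{-c\beta}\qquad\text{for }t\le t_* .
\end{equation}
\end{prop}

\begin{proof}
1. By (F) we may delete all rings outside $B(0,2T^2)$; the proof of Lemma~\ref{lem_circ} is unaffected. For a tile $q$, let $\hat q$ be its $2L$-neighbourhood. Call $q$ active if $\eta^{\hat q}$ fails to be dilute at some site and time. By Lemma~\ref{lem_nucl}, this has probability at most $CL^2T\e^{-\beta\Gamma(h)}$. The tiles fall into $25$ classes, within each of which these events are independent. So (a) follows from (P) and \eqref{scales2}.

2. Starting from the active tiles, repeatedly replace two rectangles at distance at most $3L$ by the smallest rectangle containing both, as in bootstrap percolation \cite{AL}. By induction, a rectangle built from $j$ tiles has diameter at most $(4j-3)L$. The first one built from more than $\beta$ tiles would have diameter at most $8\beta L$, contradicting (a). We thus end with rectangles of diameter at most $4\beta L$ and mutual distances above $3L$. Let $Z$ be their union.

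3. We claim that, for each inactive tile $q$ and each integer $0\le j\le\lceil t_*/\tau\rceil$,
\begin{equation}\label{induct}
\eta_t(x)=\eta^{\hat q}_t(x)\qquad\text{if }t\le j\tau,\quad\dist(x,q)\le2L-jD,\quad\dist(x,Z)>jD .
\end{equation}
Note that $jD\le L$. The case $j=0$ is trivial. Assume \eqref{induct} for $j$, and let $x$ satisfy the conditions for $j+1$.

The tile containing $x$ is inactive. By \eqref{induct} for that tile, $\eta_{j\tau}$ has at most $\beta$ minus spins in $B(x,V\tau)$ outside the $jD$-neighbourhood of $Z$. This neighbourhood consists of rectangles, of which the ball meets at most one. That rectangle is farther than $D$ from $x$, so it lies in a half-plane $\{e\cdot(y-x)<-D\}$.

Lemma~\ref{lem_circ} now gives a circuit around $x$ in $B(x,D)$ which is plus for $\eta$ during $[j\tau,(j+1)\tau]$. It is also plus for $\eta^{\hat q}\ge\eta$. The two processes agree on $B(x,D)$ at time $j\tau$, so they continue to agree inside the circuit. This proves \eqref{induct}.

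4. If $x$ is as in (b), then $\dist(B(x,\e^\beta),Z)>L$. Hence \eqref{induct}, applied to the tile containing $x$, proves (b). In particular, $\eta_t$ fails to be dilute at $0$ with probability at most $C\beta^4L^2T\e^{-\beta\Gamma(h)}\le\e^{-c\beta}$. For the original, translation-invariant process, averaging over $B(0,\e^\beta)$ gives \eqref{density}.
\end{proof}

\subsection{The retreat of an interface}

\begin{prop}\label{prop_adv}
Let $t'\le t$. W.o.p., if $x\in\cD_t$, there is $y\in\cD_{t'}\cap B(x,3VT)$ with
\[
u\cdot(y-x)\ge-(1+2\eps)v(u)(t-t')-\beta^4LT/\rho .
\]
\end{prop}

\begin{proof}
1. Suppose first that $t=t'+\tau$ and that $\eta_{t'}$ is dilute at $x$. We show that there is an ancestor with gain at least $-H$, where $H=(1+2\eps)v(u)\tau+\beta^4$.

Call a site an obstacle if it is minus in $\eta_{t'}$ or has a rare ring in $[t',t]$. By Lemma~\ref{lem_circ}, each $y\in B(x,2V\tau)$ is surrounded by a circuit in $B(y,D)$ which is plus for $\eta$ throughout $[t',t]$. If $B(y,D)$ contains no obstacle, no spin inside the circuit can flip, so $\eta$ stays plus at $y$.

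Choose successive ancestors in steps of length $w=\beta^2$. If there is no obstacle within distance $2Vw$ of the current site, Lemma~\ref{lem_step} gives a minus spin of $\xi$, which lies in $\cD$ by the last paragraph. These steps lose at most $(1+\eps)v(u)\tau$ in total. In the other steps we take any ancestor, and $u\cdot y$ stays within $C\beta^2$ of its value at an obstacle.

If the total gain is below $-H$, the latter steps cover a subset of $[-H,0]$ of length at least $\eps H/2$. This requires $\eps H/C\beta^2$ obstacles in $\{y\in B(x,2V\tau)\colon|u\cdot(y-x)|\le2H\}$. But by diluteness and (P), this set contains at most $\beta+\beta(1\vee CH\e^{-2\beta\delta})$ obstacles, which is fewer.

2. In general, put the origin at $x$ and go back in steps of length $\tau$. By Proposition~\ref{prop_meta}(b), Step 1 applies unless the current site is within $\beta^2L$ of an active tile. In that case we take any ancestor. During a time $\rho$, at most $\beta$ active tiles are involved, by Proposition~\ref{prop_meta}(a). The exceptional steps during that time thus sweep a set of values of $u\cdot y$ of length at most $C\beta^3L$. A last incomplete step costs at most $2V\tau$, by (F). By the covering argument, the total loss is at most
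\[
(1+2\eps)v(u)(t-t')+2\beta^4T/\tau+C\beta^3LT/\rho .
\]
Since $\beta^4T/\tau=\beta^2L$, the result follows.
\end{proof}

\section{Periodic field}\label{sec_per}

We return to $F(t)=\lambda(t/T)$. For a trajectory $\xi$, let
\[
\cD(r,t)=\{x\colon\xi_t(x)\ne\Phi_{r,t}(+)(x)\}.
\]
Except in Subsection~\ref{ssec_sync}, we assume (D) or (A). We use the scales \eqref{scales} with $h=\lambda_-$, and set $\Delta=\beta^{16}LT/\rho$. By \eqref{scales2}, $\Delta=o(T)$.

\subsection{The motion during one period}

The next lemma renews the reference trajectory at the start of a favourable interval. The defects accumulated by the old one are erased at negligible cost.

\begin{lemma}\label{lem_cycle}
Let $t_0\le t_1\le t_2<t_3\le t_0+2T$ be fixed multiples of $T$ by real numbers. Assume $F\ge g>0$ on $[t_2,t_3]$, and let $\delta\le g/4$. W.o.p., if $x\in\cD(t_2,t_3)$, there is $y\in\cD(t_0,t_1)\cap B(x,6VT)$ with
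\begin{equation}\label{cyc1}
u\cdot(y-x)\ge v(u)\bigl[(t_3-t_2)-(t_2-t_1)-4\eps T\bigr]-\Delta .
\end{equation}
For $u\in\{\pm e_1,\pm e_2\}$, one can achieve
\begin{equation}\label{cyc2}
u\cdot(y-x)\ge T\e^{-\beta(1-g/2+2\delta)}-\Delta .
\end{equation}
\end{lemma}

\begin{proof}
Put the origin at $x$. Let $r=\beta^3L$ and $t'=t_2+M\beta^{18}+Mr$, so that $t'-t_2\le C\beta^{13}L$. Go back from $t_3$ to $t'$ by Proposition~\ref{prop_fav}(a), in steps of length $\tau$. We reach $x'\in\cD(t_2,t')$ with gain at least $(1-2\eps)v(u)(t_3-t_2)-C\beta^{15}L$. For \eqref{cyc2}, use Proposition~\ref{prop_fav}(c) instead, which gains at least $cT/\beta\tau_g-L$. In both cases an initial incomplete step costs less than $L$, by (F).

By Proposition~\ref{prop_fav}(b), the set $\cD(t_2,t_2+M\beta^{18})\cap B(x',VMr)$ contains more than $\beta$ points at mutual distances at least $r$. Apply Proposition~\ref{prop_meta} to $\Phi_{t_0,\cdot}(+)$. At most $\beta$ active tiles are nearby, and each is within $\beta^2L$ of at most one of these points. So $\Phi_{t_0,t_2}(+)$ is dilute at one of the points, say $z$.

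By Proposition~\ref{prop_fav}(b) again, $\xi_{t_2}$ has more than $\beta$ minus spins in $B(z,VM\beta^{18})\subset B(z,\e^\beta)$. One of them therefore lies in $\cD(t_0,t_2)$. It is within $C\beta^{13}L$ of $x'$. From there we go back to $t_1$ by Proposition~\ref{prop_adv}.
\end{proof}

Under (D), the open set $\{\lambda>0\}\subset\R/\Z$ has measure above $\frac12$. Choose in it finitely many disjoint closed intervals, of positive lengths adding up to more than $\frac12$. Under (A), choose an interval on which $\lambda\ge g$ for some $g>\lambda_-$. If both conditions hold, arrange that the latter interval is one of the former. After a shift of time, $[0,\varphi_0]$ is one of the chosen intervals, namely the latter one if (A) holds. Define
\[
X_n=\cD\bigl(nT,(n+\varphi_0)T\bigr).
\]
Let $\mathcal U$ be $\{\pm(1,1)\}$ if only (D) holds, $\{\pm e_1\}$ if only (A) holds, and the set of all directions if both hold.

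\begin{prop}\label{prop_period}
There are an integer $R\le CT$ and a random set $\cE\subset\Z^2\times\Z$ of \emph{errors} with the following properties.
\begin{enumerate}
\item[\rm(a)] The event $(x,n)\notin\cE$ holds w.o.p.\ and depends only on the rings in $B(x,2R)\times[(n-1)T,(n+\varphi_0)T]$.
\item[\rm(b)] If $(x,n)\notin\cE$, no chain of $R$ rings in this time interval ends in $B(x,R)$.
\item[\rm(c)] If $(x,n)\notin\cE$ and $x\in X_n$, then for each $u\in\mathcal U$ there is $y\in X_{n-1}\cap B(x,R)$ with $u\cdot(y-x)\ge2$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $R$ be a large multiple of $T$. Declare $(x,n)\notin\cE$ if the conclusions of (b) and (c) hold, the latter for every choice of $\xi_{(n-1)T}$. When there are no long chains, the spins in $B(x,R)$ depend only on data in $B(x,2R)$. This gives the locality in (a). In view of (F), it remains to show that the conclusion of (c) holds w.o.p. It suffices to obtain a gain of at least $\Delta$ for each given $u$, since all directions can be approximated to within $1/R$ by $O(R)$ of them.

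Under (D), apply \eqref{cyc1} to the consecutive pairs of chosen intervals in one period. For small $\eps$, the total gain is at least
\begin{equation}\label{total}
c\,v(u)T-C\Delta .
\end{equation}
This exceeds $\Delta$ for $u=\pm(1,1)$.

Under (A), we have $\rho=T$ and $\Delta=\beta^{18}T\e^{-\beta(1-\lambda_-/2-\delta)}$. Take $6\delta<g-\lambda_-$, and apply \eqref{cyc2} to two successive copies of $[0,\varphi_0T]$. The gain along each axis direction is at least $\beta^2\Delta$.

If both conditions hold, take $u=(\theta,1)$ with $0\le\theta\le1$, by symmetry. If $\theta\ge\beta\Delta/T$, use \eqref{total} and $v(u)\ge\theta/2$. Otherwise use the site $y$ found for $e_2$. Its gain in direction $u$ is at least $\beta^2\Delta-\theta R\ge\Delta$.
\end{proof}

\subsection{Stability of the plus phase}\label{ssec_stab}

We need Toom's theorem with polynomial dependence on the range. The walk in the following proof is a Toom cycle, and its construction by exploration and loop erasure is taken from \cite{SST}.

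Let $\cE\subset\Z^3$ be a random set and $R,r\ge1$. Suppose that $\fP\{\zeta\in\cE\}\le p$ for all $\zeta$, and that these events are independent for points at mutual distances above $r$. Put $K=162R^2r^3$. Let $A(\zeta,k)$ be the event that there are $\zeta_1,\dots,\zeta_k\in\cE$, at mutual distances above $r$, with $\sum_{i=1}^k|\zeta_i-\zeta_{i-1}|\le Kk$, where $\zeta_0=\zeta$. The number of such sequences is at most $\e^k(\sum_{d\in\Z^3}\e^{-|d|/K})^k$. Hence
\begin{equation}\label{peierls}
\fP\bigl(A(\zeta,k)\bigr)\le(CK^3p)^k .
\end{equation}

\begin{lemma}\label{lem_toom}
Let $X\subset\Z^3$ and let $u$ be a direction. Assume that each $\zeta=(x,n)\in X\setminus\cE$ has two \emph{parents} $\zeta^\pm=(y^\pm,n-1)\in X$, with $|y^\pm-x|\le R$ and $\pm u\cdot(y^\pm-x)\ge1$. If $\zeta\in X$ has finitely many iterated parents, then $A(\zeta,k)$ holds for some $k\ge1$.
\end{lemma}

\begin{proof}
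We construct a closed walk from $\zeta$ along the edges joining points to their parents. Minima and maxima refer to the time coordinate. Start with the walk of length zero, regarded as having one minimum, and repeat two operations.

First, replace each vertex $\omega\notin\cE$ on the lowest level of the walk by the sequence $\omega,\omega^+,\omega,\omega^-,\omega$. Second, as long as some vertex on the new lowest level is visited twice, erase the part of the walk between the two visits.

After each round, the local minima are distinct, and those above the lowest level lie in $\cE$. Moreover, every step not adjacent to an interior local maximum increases $u\cdot x$ by at least $1$. Indeed, this holds for the first and last of the four new steps, and the other two are adjacent to the middle copy of $\omega$. An erasure either keeps an interior maximum with both of its steps, or removes all three.

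The procedure terminates by assumption. The final walk has $j\ge1$ distinct local minima, all in $\cE$, and $j-1$ interior maxima. The $2(j-1)$ steps adjacent to these maxima each decrease $u\cdot x$ by at most $2R$. As the walk is closed, it has at most $6Rj$ steps, and thus length at most $6R^2j$. Among the minima we can select $k\ge j/(3r)^3$ at mutual distances above $r$. Listed in the order of the walk, they realize $A(\zeta,k)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_stab}]
Take $\xi_t=\Phi_{0,t}(+)$, so that $X_0=\emptyset$. By Proposition~\ref{prop_period}, Lemma~\ref{lem_toom} applies to $X=\{(x,n)\colon n\ge0,\ x\in X_n\}$ with $r=4R$. Here $K=\e^{O(\beta)}$, while $p$ is smaller than any exponential in $\beta$. By \eqref{peierls}, $x\notin X_n$ w.o.p., uniformly in $x$ and $n\ge0$.

By (F), it follows that w.o.p.\ $\xi_t(0)=\Phi_{nT,t}(+)(0)$ for $(n+\varphi_0)T\le t\le(n+2)T$. Together with \eqref{density}, this gives $\fP\{\xi_t(0)=-1\}\le\e^{-c\beta}$ for all $t\ge0$. Finally, periodicity yields $m^+(t)=\lim_{n\to\infty}\E\,\xi_{t+nT}(0)$.
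\end{proof}

\subsection{Instability of the minus phase}\label{ssec_uniq}

\begin{proof}[Proof of Theorem~\ref{thm_uniq}]
We use the sets $X_n$, $n\in\Z$, of the smallest trajectory $\xi^-$. Let $S=4R^2$ and $N=4S$. Discs are closed and refer to the Euclidean norm $\|\cdot\|$.

1. \emph{Large discs grow.} Suppose that $X_{n-1}$ misses a disc of radius $a\ge S$ and centre $o$. Then $X_n$ misses the concentric disc of radius $a+\frac12$, except possibly at errors. Indeed, let $x\in X_n$, $(x,n)\notin\cE$ and $d=\|x-o\|\le a+\frac12$. Proposition~\ref{prop_period}(c), with $u$ pointing from $x$ to $o$, gives $y\in X_{n-1}$ with $\|y-o\|^2\le d^2-2d+2R^2\le a^2$. This is a contradiction.

2. \emph{Coarse-graining.} Let $O_z$ be the disc of radius $2S$ around $Sz$. We call $(z,k)\in\Z^2\times\Z$
\begin{itemize}
\item \emph{tainted} if $X_{kN}$ meets $O_z$;
\item \emph{closed} if there is an error $(x,n)$ with $|x-Sz|\le5S$ and $(k-1)N<n\le kN$, and \emph{open} otherwise;
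\item \emph{seeded} if, during $[kNT-1,kNT]$, every site of $O_z$ has a plus ring with $U\le\e^{-5\beta}$ and no minus ring.
\end{itemize}
A point is w.o.p.\ open, and the events of being closed depend on disjoint sets of rings for points at distance above $12$. A point is seeded with some probability $p_0(\beta)>0$, and then $\xi^-_{kNT}$ is plus on $O_z$.

Let $(z,k)$ be open and $z'=z\pm e_1$. If $(z',k-1)$ is untainted or seeded, then $X_{(k-1)N}$ misses the disc of radius $S$ around $Sz'$. In the seeded case this uses Proposition~\ref{prop_period}(b). By Step 1, $X_{kN}$ misses the concentric disc of radius $3S$, which contains $O_z$. Therefore, \emph{if $(z,k)$ is tainted and open, both $(z\pm e_1,k-1)$ are tainted and not seeded.}

3. \emph{Tainted points require closed points.} Give each open point $(z,k)$ the parents $(z\pm e_1,k-1)$, and give closed points none. The set of iterated parents of a fixed point on level $k$ is determined by the rings after time $kNT$. Given these rings, this set, if non-empty, contains a seeded point with probability at least $p_0$. Exploring level by level, we find that almost surely the iterated parents are finite in number or include a seeded point.

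For a tainted point, Step 2 excludes the second alternative. Apply Lemma~\ref{lem_toom} to the tainted points, with the closed points as errors, range $1$ and $r=12$. Then $K$ is an absolute constant. Every point $\zeta$ which is tainted or closed satisfies $A(\zeta,k)$ for some $k$, and $\fP(A(\zeta,k))\le\e^{-\beta k}$ by \eqref{peierls}.

4. \emph{These points do not percolate.} Suppose that a finite path of tainted or closed points, with steps of length at most $3$, leads from $\zeta_0$ to distance $n$. Attach to each of its points $\zeta$ a ball $B(\zeta,2Kk)\subset\Z^3$ such that $A(\zeta,k)$ holds. By Vitali's lemma, there is a disjoint subfamily whose threefold dilations cover the path. From it we extract disjoint balls $B(\zeta_i,2Kk_i)$, $1\le i\le j$, with
\[
|\zeta_1-\zeta_0|\le Ck_1,\qquad|\zeta_{i+1}-\zeta_i|\le C(k_i+k_{i+1}),\qquad\sum k_i\ge cn .
\]
The events $A(\zeta_i,k_i)$ are independent. Given the $k_i$, there are at most $\prod Ck_i^6$ choices of centres. Such a path therefore exists with probability at most
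\[
2^{-cn}\sum_{j\ge1}\Bigl(\sum_{k\ge1}Ck^6\,2^k\e^{-\beta k}\Bigr)^j ,
\]
which tends to $0$ as $n\to\infty$.

5. \emph{Conclusion.} A disagreement between $\xi^-$ and $\xi^+$ can be created only next to an existing one. So any disagreement lies on a nearest-neighbour space--time path of disagreements extending back to time $-\infty$. Let $(x,t)$ be on this path. Choose $z$, $n$ and $k$ with
\[
|x-Sz|\le S/2,\qquad(n-1+\varphi_0)T<t\le(n+\varphi_0)T,\qquad k=\lceil n/N\rceil .
\]
Suppose that $(z,k)$ is open and $(z,k-1)$ is untainted. Then $X_{n-1}$ misses $O_z$, by Step 1. Since $\xi^-\le\xi^+\le\Phi_{(n-1)T,\cdot}(+)$, the trajectories $\xi^\pm$ agree on $O_z$ at time $(n-1+\varphi_0)T$. By Proposition~\ref{prop_period}(b) they agree at $(x,t)$, a contradiction.

A disagreement thus produces an unbounded path of tainted or closed points with steps of length at most $3$. By Step 4, this has probability zero.
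\end{proof}

\subsection{The synchronized regime}\label{ssec_sync}

\begin{proof}[Proof of Theorem~\ref{thm_sync}]
By symmetry, assume $\lambda_+>\lc$, and let $\lambda(\varphi_1)>\lc$. After a shift of time, $0<\varphi_1<1$ and $\lambda\ge g$ on $[0,\varphi_1]$, for some $g\in(\lc,h_0)$. Choose $\kappa(g)<\mu_1<\mu_2<\mu$, and let $\xi_t=\Phi_{0,t}(-)$.

1. Let $Q$ be a square of side $n$, with $8/g\le n\le\beta^{30}$. Consider its Gibbs measure with field $g$ and minus boundary condition. If $j$ spins of $Q$ are minus, at most $j/n$ rows and $j/n$ columns are entirely minus. The plus set then has perimeter at least $4n-4j/n$. So the energy exceeds that of the plus configuration by at least $gj-4j/n\ge gj/2$. The Gibbs probability of at least $j\ge1$ minus spins is thus at most
\[
\sum_{i\ge j}\bigl(n^2\e^{-\beta g/2}\bigr)^i\le\e^{-\beta gj/3}.
\]
By monotonicity, once $\xi$ is plus on $Q$ at a stopping time, the same bound applies at any later fixed time up to $\varphi_1T$.

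2. Take $Q$ of fixed size. By (DS) and monotonicity, each time interval of length $\e^{\beta\mu_1}$ ends with $Q$ plus with conditional probability at least $\frac12$. So this happens w.o.p.\ before time $\e^{\beta\mu_2}$. By Step 1, a given spin is minus at time $\e^{\beta\mu_2}$ with probability at most $2\e^{-\beta g/3}$. Consequently, each interval of length $\e^{\beta\mu_2}$ ends with $B(x,\beta^{29})$ plus with conditional probability at least $\frac12$.

Repeat the argument with this larger square. At time $t'=\varphi_1T/2$, rounded to a multiple of $\beta^{18}$, the square contains w.o.p.\ at most $\beta$ minus spins. By Proposition~\ref{prop_fav}(b), $x\notin\cD(0,t'+M\beta^{18})$. With (F), we conclude that w.o.p.
\begin{equation}\label{couple}
\Phi_{0,t}(-)(0)=\Phi_{0,t}(+)(0)\qquad\text{for all }t\in[\varphi_1T,2T].
\end{equation}

3. Let $d_n$ be the probability in \eqref{coal} for $t=r+2nT$. Let $\mathcal B$ be the event that the trajectories started from $+$ and $-$ at time $r+2nT$ disagree at the origin a time $2T$ later. Every interval of length $2T$ contains a translate of $[0,\varphi_1T]$ by a multiple of $T$. By \eqref{couple} and monotonicity, $\mathcal B$ fails w.o.p.

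Let $\Lambda$ be the length of the longest chain in this interval ending at the origin. A disagreement at step $n+1$ requires both $\mathcal B$ and a disagreement in $B(0,\Lambda)$ at step $n$. Since $\mathcal B$ and $\Lambda$ are independent of the past,
\[
d_{n+1}\le d_n\,\E\bigl[(2\Lambda+1)^21_{\mathcal B}\bigr]\le CT^2\,\fP(\mathcal B)^{1/2}d_n\le\e^{-\beta}d_n .
\]
The probability in \eqref{coal} decreases as $r$ decreases, so \eqref{coal} follows for all $r\le t$, and with it ergodicity.

4. On $[0,\varphi_2T]$ we have $F\ge-h$ for some $h\in(0,\lc)$, that is, with $\mu<\kappa(h)$. By \eqref{couple}, w.o.p.\ $\xi^\pm_t(0)=\Phi_{0,t}(+)(0)$ on $[\varphi_1T,\varphi_2T]$. The bound on $m$ now follows from \eqref{density}.
\end{proof}

\end{document}
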